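\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{fact}[claim]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{alg}{Algorithm}

\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\pc}{\mathrm{pc}}
\newcommand{\dham}{\delta_{\mathrm{HAM}}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\title{Testing Hamiltonicity in Minor-Free Graphs\\ with Nearly Optimal Query Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

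\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the query complexity of testing Hamiltonicity in graphs that exclude a fixed non-planar minor. Levi and Shoshan (RANDOM 2021) gave a tester for minor-free graphs of unbounded degree with two-sided error, $\poly(1/\eps)$ queries and running time $2^{\poly(1/\eps)}$. In the same setting we prove the following.
\begin{enumerate}
\item The distance from Hamiltonicity can be approximated to within $\eps n$ with $\tO(1/\eps^2)$ queries.
\item Hamiltonicity can be tested with \emph{one-sided} error with $\tO(1/\eps^2)$ queries.
\item Every tester needs $\Omega(1/\eps^2)$ queries, even with two-sided error and even on planar graphs of maximum degree $4$.
\end{enumerate}
Both algorithms run in time $2^{\tO(1/\eps)}$, and time $2^{o(1/\eps)}$ is impossible under randomized Gap-ETH.

The algorithms replace the partition oracle by a \emph{soft partition oracle}, which samples from a partition of unity on the vertices. The same tool tests planarity of bounded degree graphs, with no promise on the input, using $\tO(1/\eps^2)$ queries.
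\end{abstract}

\section{Introduction}
Testing whether a bounded degree graph is Hamiltonian requires a linear number of queries~\cite{YI10,Gol20}. Levi and Shoshan~\cite{LS21} showed that the picture changes when the input is promised to exclude a fixed minor. Then $\poly(1/\eps)$ queries suffice, whatever the degrees are. Their tester discards the vertices of high degree and applies the partition oracle of Kumar, Seshadhri and Stolman~\cite{KSS21} to the rest.

This leaves two questions. The first is the correct polynomial. The exponents that come from known oracles are very large. Even the cheaper covering oracle designed in~\cite{LS21} for bounded degrees has a size bound of $O(\eps^{-640}\log^2(1/\eps))$. The second is whether two-sided error is necessary when the degrees are unbounded. A one-sided tester must find a proof that the graph is not Hamiltonian, and such a proof cannot ignore the vertices of high degree. We answer both questions.

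\subsection{Our Results}
Throughout, $n$ is the number of vertices, constants may depend on the excluded minor, and $\tO$ hides a fixed power of $\log(1/\eps)$.

\subsubsection{Testing Hamiltonicity}
For minor-free graphs of unbounded degree we approximate the distance from Hamiltonicity to within $\eps n$ with $\tO(\eps^{-2})$ queries (Theorem~\ref{thm:est}). This gives a tolerant tester. We also give a one-sided tester with $\tO(\eps^{-2})$ queries (Theorem~\ref{thm:one}). To our knowledge, no one-sided tester with complexity independent of $n$ was known without a degree bound. Both algorithms take time $2^{\tO(1/\eps)}$.

\subsubsection{Lower bounds}
We show that $\Omega(\eps^{-2})$ queries are needed already for non-tolerant two-sided testing of planar graphs of maximum degree $4$ (Theorem~\ref{thm:lb}). Hence, for every proper minor-closed class that contains the planar graphs, one-sided, two-sided and tolerant testing all have query complexity $\widetilde\Theta(\eps^{-2})$. Under randomized Gap-ETH the exponent in the running time is also optimal up to logarithmic factors. We do not know whether these logarithmic factors can be removed.

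\subsubsection{Testing monotone and additive properties}
For constant degree, we test every monotone and additive property of minor-free graphs with $\tO(\eps^{-2})$ queries (Theorem~\ref{thm:mon}). If the property itself excludes a minor, as planarity does, no promise is needed. The previous bounds were polynomials of much larger degree~\cite{KSS19,KSS21,LS21}.

\subsection{Related Work}
\subsubsection{Partition oracles}
The first partition oracle, due to Hassidim et al.~\cite{HKNO09}, has complexity exponential in $\poly(1/\eps)$. Levi and Ron~\cite{LR15} made it quasi-polynomial, and Kumar, Seshadhri and Stolman~\cite{KSS19,KSS21} reached a polynomial bound by analyzing random walks. Kumar, Lahiri and Seshadhri~\cite{KLS26} recently shortened the random seed of that oracle. The observation that a weaker kind of oracle can be cheaper and still suffice for testing is from~\cite{LS21}.

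\subsubsection{Testing Hamiltonicity}
The linear lower bounds for bounded degree graphs are due to Yoshida and Ito~\cite{YI10} and Goldreich~\cite{Gol20}. Adler and K\"ohler~\cite{AK22} gave explicit hard instances for one-sided testers. For minor-free graphs of maximum degree $d$, a one-sided tester with $\poly(d/\eps)$ queries appears in~\cite{LS21}.

\subsubsection{Testing properties of minor-free graphs}
Basu, Kumar and Seshadhri~\cite{BKS21} showed that the hardest properties of bounded degree planar graphs have complexity $\exp(\Theta(\eps^{-2}))$. For unbounded degrees, Czumaj and Sohler~\cite{CS19} characterized one-sided testability by forbidden subgraphs. Their model allows only random neighbor queries, while we use degree and neighbor queries, so Theorem~\ref{thm:one} does not conflict with their result. See Peng and Yu~\cite{PY26} for another gap between these models.

\subsection{Our algorithms for minor-free unbounded degree graphs}
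\subsubsection{Soft partition oracles}
We write the constant function $1$ as a sum of non-negative functions, called pieces, that have small supports and vary slowly along most edges. On query $v$, the oracle returns a piece with probability equal to its value at $v$. Different calls need no coordination. At scale $t$, a call costs about $t$ queries, and the pieces behave like parts with boundary-to-volume ratio $1/\sqrt t$, as squares do in a grid.

The pieces come from the solution path of $\ell_1$-regularized PageRank~\cite{ACL06,FRSCM19}. The monotonicity of this path and its local computation are known~\cite{HFM21,WY26}. We sample a piece exactly by coupling the path with a random walk, in the spirit of the Diaconis--Fill coupling used in~\cite{AP09}. To bound the sizes we use the spreading weights of Kelner et al.~\cite{KLPT11}, following Lee's method~\cite{Lee21} of controlling random walks by such weights.

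\subsubsection{Approximating the distance from Hamiltonicity}
Solving the path cover problem inside each piece at scale $t\approx\eps^{-2}$ gives error $\eps n$. Plain sampling would then cost about $\eps^{-4}$ queries. Instead we use the multilevel Monte Carlo method~\cite{Gil08} and estimate the difference between scales $t$ and $2t$. We compare two local optima on the product of two pieces. An exchange argument shows that the normalized difference has variance about $1/t$. Thus about $1/(\eps^2t)$ samples suffice, and each scale costs $\tO(\eps^{-2})$.

\subsubsection{Testing with one-sided error}
We look for a set whose minimum path cover is too large for its number of neighbors. Suppose first that removing some set $Y$ leaves many more than $|Y|$ components. Then many components share a few neighbors, and we find such a group by a local flow computation, similar to that of~\cite{OZ14}. Otherwise, vertices of high degree contribute little to boundaries. In that case, if the oracle rarely finds a proof, we can repeatedly halve a set that contains most endpoints of an optimal path cover. This ends in a contradiction.

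\subsection{Our results for bounded degree graphs}
For the lower bound we take a hard linear system with $O(k)$ equations, as in Bogdanov, Obata and Trevisan~\cite{BOT02}, where $k\approx1/\eps$. We hide each right-hand side as the parity of $k$ bits. Drawing the system in the plane increases its size to $O(k^2)$ and keeps $\Omega(k)$ violated constraints. Marx~\cite{Mar07} used this trade-off for lower bounds on running time. We then pass to Hamiltonicity using the exclusive-or gadget of Garey, Johnson and Tarjan~\cite{GJT76}. The tester for monotone and additive properties uses a simpler form of the halving argument.

\section{Preliminaries}
The input is a simple graph $G=(V,E)$ with $V=[n]$. An algorithm knows $n$ and may ask for the degree or the $i$th neighbor of a vertex. The graph is \emph{$\eps$-far} from a property if more than $\eps n$ edges must be changed to obtain it. We assume $\eps\le1/2$, and $\log$ is to base $2$. For $S\subseteq V$, let $N(S)$ be the set of vertices outside $S$ with a neighbor in $S$, and let $N[S]=S\cup N(S)$.

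The \emph{volume} of $v$ is $\pi(v)=\deg(v)+1$. We write $\pi(S)=\sum_{v\in S}\pi(v)$ and $\Pi=\pi(V)$. For functions we write $\pi(f)=\sum_v\pi(v)f(v)$ and $\langle f,g\rangle=\pi(fg)$. To \emph{read} $v$ is to query all its neighbors and their degrees, which costs $O(\pi(v))$ queries.

\subsection{Soft partitions}
For an edge $e=\{u,v\}$ and a function $g\ge0$, put
\[
c_e=\frac1{\pi(u)+\pi(v)},\quad \bar g(e)=g(u)+g(v),\quad \nabla g(e)=|g(u)-g(v)|,\quad \sigma_g(e)=\Big(\sqrt{g(u)}-\sqrt{g(v)}\Big)^2 .
\]
Note that $\sum_{e\ni v}c_e\le1$ for every $v$, and that $(\nabla g)^2\le2\bar g\,\sigma_g$. The \emph{energy} of $g$ is $\En(g)=\sum_ec_e\sigma_g(e)$.

\begin{definition}
A \emph{soft partition} is a finite set $\calP$ of \emph{pieces} $a$, each with a function $g_a:V\to[0,1]$, such that $\sum_ag_a(v)=1$ for all $v$. Its energy is $\En(\calP)=\sum_a\En(g_a)$. An \emph{oracle} for $\calP$, on query $v$, returns piece $a$ with probability $g_a(v)$, together with a positive multiple of $g_a$. Different calls are independent.
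\end{definition}

\subsection{Graph minors}
Fix $r\ge3$. From now on \emph{minor-free} means $K_r$-minor-free. We use three known results.

\begin{fact}[\cite{Mad67}]\label{f:sparse}
There is an integer $\kappa=\kappa(r)$ such that every minor-free graph on $N$ vertices has at most $\kappa N$ edges. Hence its vertices can be ordered so that each has at most $2\kappa$ later neighbors. In particular $\Pi\le(2\kappa+1)n$.
\end{fact}

\begin{fact}[\cite{AST90}]\label{f:tw}
A tree decomposition of width $O(\sqrt N)$ of a minor-free graph on $N$ vertices can be found in polynomial time.
\end{fact}

Given vertex weights $\omega\ge0$, the $\omega$-distance of two vertices is the least total weight of a path joining them, endpoints included.

\begin{fact}[\cite{KLPT11}; see also~\cite{Lee21}]\label{f:spread}
For every minor-free graph on $N$ vertices and every integer $M\ge1$ there are weights $\omega\ge0$ with $\sum_v\omega(v)^2=O(N/M)$ such that every set of $M$ vertices contains two vertices, possibly equal, at $\omega$-distance at least $1$.
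\end{fact}

In the terminology of~\cite{KLPT11}, this is the existence of an $(M,\Omega(\sqrt{M/N}))$-spreading weight, after rescaling. For $M=O(1)$ one takes $\omega\equiv1$, and for $M>N$ one takes $\omega\equiv0$.

A \emph{volume sample} with normalization $Z\ge\Pi$ equals $v$ with probability $\pi(v)/Z$, and equals $\bot$ with the remaining probability. The next claim is a variant of the sampler of Eden, Ron and Rosenbaum~\cite{ERR19}. It is proved in the appendix.

\begin{claim}\label{c:sample}
In a minor-free graph, $O(\log(1/\delta))$ queries suffice to produce a volume sample up to total variation distance $\delta$, with a known normalization $Z=O(n\log(1/\delta))$.
\end{claim}

Our algorithms use $\tO(\eps^{-2})$ samples. We take $\delta$ to be a small constant times $\eps^3$ and treat the samples as exact, which changes the success probability by at most $1/100$. Thus $Z=O(n\log(1/\eps))$.

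\subsection{Hamiltonian paths and minimum path covers}
As in~\cite{LS21}, a graph is \emph{Hamiltonian} if it has a Hamiltonian path, and $\dham(G)$ is the number of edges that must be added to create one. Let $\pc(G)$ be the least number of vertex-disjoint paths that cover $V$. Then $\dham(G)=\pc(G)-1$~\cite{LS21}. A \emph{linear forest} is the edge set of a family of vertex-disjoint paths. A largest linear forest has $n-\pc(G)$ edges. By Fact~\ref{f:tw} and standard dynamic programming, a linear forest of maximum weight in an $N$-vertex minor-free graph can be found in time $2^{O(\sqrt N\log N)}$.

\section{Algorithms for minor-free graphs with unbounded degrees}

\subsection{Soft partition oracle}
This section establishes the following theorem.

\begin{theorem}\label{thm:oracle}
For every graph $G$ and integer $t\ge2$, Algorithm~\ref{a:oracle} is an oracle for a soft partition $\calP_t$ with two kinds of pieces. A \emph{trivial} piece is supported on one vertex. A \emph{proper} piece $a$ has a support $A_a$, which the oracle reads when it returns $a$, and a size $s_a=\max\{t,\pi(A_a)\}\le2t^2$. The following hold.
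\begin{enumerate}
\item\label{o:en} $\sum_{a\text{ proper}}\En(g_a)=O(\Pi\log^2t/t)$.
\item\label{o:cap} A call can be run with a \emph{cap} $M$. It then makes $O(t+\min\{M,t^2\})$ queries in expectation, and reports its piece $a$ exactly when $a$ is proper and $s_a\le M$.
\end{enumerate}
If $G$ is minor-free, then also:
\begin{enumerate}\setcounter{enumi}{2}
\item\label{o:triv} $\sum_{a\text{ trivial}}\sum_vg_a(v)$ and $\En(\calP_t)$ are both $O(n\log^2t/t)$.
\item\label{o:size} $\sum_{a\text{ proper}}s_a\En(g_a)=O(n\log^4t)$.
\item\label{o:cost} If $q(v)$ is the expected number of queries of a call on $v$, then $\pi(q)=O(nt\log^3t)$.
\end{enumerate}
\end{theorem}

\subsubsection{The random walk}
Call $v$ \emph{light} if $\pi(v)\le t$, and let $V_t$ be the set of light vertices. On functions on $V_t$ define
\[
(Lf)(v)=\frac1{\pi(v)}\sum_{w\in V_t:\ \{v,w\}\in E}c_{vw}\,(f(v)-f(w)).
\]
Then $\langle f,Lf'\rangle=\sum c_{vw}(f(v)-f(w))(f'(v)-f'(w))$, where the sum is over the edges of $G[V_t]$. The matrix $I-L$ defines a Markov chain that is reversible with respect to $\pi$. One step costs $O(1)$ queries: pick a uniform neighbor $w$ of $v$, if there is one, and if $w$ is light move to it with probability $c_{vw}\deg(v)/\pi(v)$.

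A \emph{$t$-walk} runs this chain and stops before each step with probability $1/(t+1)$. Its expected length is $t$. By summing a geometric series, the probability that a $t$-walk from $v$ ends at $u$ is $R(v,u)$, where $R=(I+tL)^{-1}$.

\begin{claim}\label{c:conf}
Let $G$ be minor-free and let $M\ge t$ be an integer. There are sets $B_u$ with $\pi(B_u)\le M$, for $u\in V_t$, such that $\sum_{u\in V_t}\pi(u)R(u,V_t\setminus B_u)=O(nt\log^2M/M)$.
\end{claim}

\begin{proof}
Attach $\deg(v)$ new leaves to every vertex $v$. The resulting graph $G^+$ is minor-free and has $\Pi$ vertices. Let $\omega^+$ be the weights that Fact~\ref{f:spread} gives for $G^+$ and $M$. For $v\in V$, let $\omega(v)$ be $\omega^+(v)$ plus the largest weight of a new leaf at $v$, if any. Then $\sum_v\omega(v)^2=O(n/M)$. Let $d(x,y)$ be the $\omega$-distance in $G$ for $x\ne y$, and put $d(x,x)=0$. This function satisfies the triangle inequality.

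For light $u$ let $B_u=\{y:d(u,y)<1/2\}$. If $B_u=\{u\}$ then $\pi(B_u)\le t\le M$. Otherwise $\omega<1/2$ on $B_u$. So $B_u$ and its new leaves form $\pi(B_u)$ vertices of $G^+$ with all $\omega^+$-distances below $1$, and therefore $\pi(B_u)<M$.

For light $x$ define $\psi_x\in\mathbb R^V$ by $\psi_x(z)=\max\{0,M^{1-4d(x,z)}-1\}$, and let $\Psi_x=\psi_x/\|\psi_x\|_2$. The vector $\psi_x$ has at most $M$ non-zero entries and norm at least $M-1$. For adjacent light $x,y$,
\[
|\psi_x(z)-\psi_y(z)|\le4\,d(x,y)\ln M\cdot(1+\psi_x(z)+\psi_y(z)).
\]
Summing squares over the two supports gives $\|\psi_x-\psi_y\|_2=O(d(x,y)\log M)\max\{\|\psi_x\|_2,\|\psi_y\|_2\}$. Hence $\|\Psi_x-\Psi_y\|_2=O((\omega(x)+\omega(y))\log M)$. If $y\notin B_u$ then $\Psi_u$ and $\Psi_y$ have disjoint supports. We apply the operator inequality $I-R\preceq tL$ to each coordinate of $\Psi$ and get
\begin{align*}
\sum_u\pi(u)R(u,V_t\setminus B_u)&\le\frac12\sum_{u,y}\pi(u)R(u,y)\|\Psi_u-\Psi_y\|_2^2=\langle\Psi,(I-R)\Psi\rangle\le t\langle\Psi,L\Psi\rangle\\
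&\le O(t\log^2M)\sum_{\{x,y\}\in E}c_{xy}(\omega(x)+\omega(y))^2=O(nt\log^2M/M).\qedhere
\end{align*}
\end{proof}

\subsubsection{The pieces}
For $A\subseteq V_t$, let $R_A(v,u)$ be the probability that a $t$-walk from $v$ lies entirely in $A$ and ends at $u$. Then $R_Af$ is the unique function that vanishes outside $A$ and satisfies $(I+tL)R_Af=f$ on $A$. Put $h_A=R_A\one$, extended by zero to $V$.

\begin{claim}\label{c:energy}
$\En(h_A)=O(\pi(A)\log t/t)$.
\end{claim}

\begin{proof}
Let $h=h_A$ and $\eta=1/(t+1)$. On $A$ we have $\eta\le h\le1$ and $Lh=(1-h)/t\le1/t$. If $x\ge y\ge0$ and $x\ge\eta$, then
\[
(\sqrt x-\sqrt y)^2\le\frac{2(x-y)^2}{x+\eta}\le2(x-y)\ln\frac{x+\eta}{y+\eta}.
\]
So the edges of $G[V_t]$ contribute at most $2\langle Lh,\ln(1+h/\eta)\rangle\le2\pi(A)\ln(t+2)/t$. At most $\pi(A)$ edges join $A$ to $V\setminus V_t$, and each contributes at most $1/t$.
\end{proof}

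Fix a light vertex $u$ and let $e_u=\one_{\{u\}}/\pi(u)$. The \emph{residual} of a function $p$ is $e_u-(I+tL)p$. The \emph{growth process} from $u$ starts with $A_1=\{u\}$, $p_0=0$ and $\rho_0=1/\pi(u)$. It maintains the following invariant at the start of stage $i$: the function $p_{i-1}$ is non-negative and vanishes outside $A_i$, and its residual equals $\rho_{i-1}$ on $A_i$ and lies in $[0,\rho_{i-1}]$ elsewhere.

In stage $i$, consider $p=p_{i-1}+\lambda h_{A_i}$ for $\lambda\ge0$. Its residual on $A_i$ is $\rho_{i-1}-\lambda$. At a light vertex $w\notin A_i$ its residual is $\frac t{\pi(w)}\sum_xc_{wx}p(x)$, summed over the neighbors $x\in A_i$ of $w$. This is non-negative and non-decreasing in $\lambda$.
\begin{itemize}
\item If $N(A_i)$ contains a light vertex, let $\lambda_i$ be the least $\lambda$ at which such a vertex has residual $\rho_{i-1}-\lambda$. Add this vertex to $A_i$ to form $A_{i+1}$, breaking ties by identifier.
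\item Otherwise let $\lambda_i=\rho_{i-1}$. This is the last stage.
\end{itemize}
In both cases set $p_i=p_{i-1}+\lambda_ih_{A_i}$ and $\rho_i=\rho_{i-1}-\lambda_i\ge0$. The invariant is preserved, and stage $i$ can be computed once $A_i$ is read. The residual of $p_i$ is $\rho_i$ on $A_i$, and the final residual is zero. Therefore
\begin{equation}\label{e:decomp}
p_i=R_{A_i}(e_u-\rho_i\one)\le R_{A_i}e_u\qquad\text{and}\qquad\sum_i\lambda_ih_{A_i}=Re_u .
\end{equation}

\begin{claim}\label{c:tail}
For $M\ge1$ let $\tau_u(M)=\sum_{i:\,\pi(A_i)>2M}\lambda_i\pi(h_{A_i})$, and let $B$ be any set with $\pi(B)\le M$. Then
\[
\sum_{i:\,\pi(A_i)\le M}\lambda_i\pi(A_i)\le1+\ln M\qquad\text{and}\qquad
2M\sum_{i:\,\pi(A_i)>2M}\lambda_i\le\tau_u(M)\le2R(u,V_t\setminus B).
\]
\end{claim}

\begin{proof}
Let $f$ be the residual of $p_{i-1}$. Since $\pi(Lp)=0$ for every $p$, the invariant gives
\begin{equation}\label{e:res}
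\rho_{i-1}\pi(A_i)\le\pi(f)=1-\pi(p_{i-1})\le1 .
\end{equation}
So the first sum is at most $\int_0^1\min\{M,1/\rho\}\,d\rho=1+\ln M$.

Now let $i$ be the first index with $\pi(A_i)>2M$. If there is none, there is nothing to prove. We have $\sum_{j\ge i}\lambda_j=\rho_{i-1}$ and $\tau_u(M)=\pi(Re_u-p_{i-1})=1-\pi(p_{i-1})$. Thus~\eqref{e:res} gives $2M\rho_{i-1}\le\tau_u(M)$. The function $Re_u-p_{i-1}=Rf$ is at most $\rho_{i-1}$, and it is also at most $Re_u$. Use the first bound on $B$ and the second outside $B$. As $\pi(y)(Re_u)(y)=R(u,y)$, we obtain
\[
\tau_u(M)\le M\rho_{i-1}+R(u,V_t\setminus B)\le\tau_u(M)/2+R(u,V_t\setminus B).\qedhere
\]
\end{proof}

For a pair $a=(u,i)$, take $A_i$ and $\lambda_i$ from the growth process from $u$, and put
\[
A_a=A_i,\qquad\beta_a=\pi(u)\lambda_i,\qquad g_a=\beta_ah_{A_a}.
\]
By~\eqref{e:decomp}, these functions sum to $\sum_uR(v,u)=1$ at each light vertex $v$. The proper pieces of $\calP_t$ are the pairs with $\beta_a>0$ and $\pi(A_a)\le2t^2$. Each vertex $v$ also has a trivial piece, whose value at $v$ brings the sum up to $1$.

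\begin{alg}[Soft partition oracle]\label{a:oracle}
\textbf{Input:} a vertex $v$ and a scale $t$. \textbf{Output:} a piece of $\calP_t$.
\begin{enumerate}
\item If $v$ is not light, return its trivial piece.
\item Perform a $t$-walk from $v$. Let $\Gamma$ be the set of visited vertices and $u$ the last one. Set $x_0=0$.
\item Run the growth process from $u$. In stage $i$:
\begin{enumerate}
\item If $\pi(A_i)>2t^2$, return the trivial piece of $v$.
\item Read the new vertex of $A_i$. Compute $p_i$ and $x_i=(R_{A_i}e_u)(v)$.
\item If $i$ is the first stage with $\Gamma\subseteq A_i$, draw $\xi$ uniformly from $(x_{i-1},x_i]$.
\item If $\xi$ has been drawn and $p_i(v)\ge\xi$, return $(u,i)$ and $h_{A_i}$.
\end{enumerate}
\end{enumerate}
\end{alg}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Let $v$ be light, and ignore Step 3(a) for the moment. The probability that the walk ends at $u$ and $\xi$ is drawn in stage $j$ is $\pi(u)(x_j-x_{j-1})$. So the pair $(u,\xi)$ has density $\pi(u)$ on $0<\xi\le(Re_u)(v)$. For $i<j$, \eqref{e:decomp} gives $p_i(v)\le x_i<\xi$. Hence the algorithm returns $(u,i)$ exactly when $p_{i-1}(v)<\xi\le p_i(v)$. This has probability $\pi(u)\lambda_ih_{A_i}(v)=g_{(u,i)}(v)$. Step 3(a) replaces the outcomes that are not proper by the trivial piece. So the algorithm is an oracle for $\calP_t$.

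Item~\ref{o:cap} follows by aborting as soon as $\pi(A_i)>M$. Item~\ref{o:en} follows from Claim~\ref{c:energy} and the first bound of Claim~\ref{c:tail}.

Let $G$ be minor-free. Claims~\ref{c:conf} and~\ref{c:tail} give
\begin{equation}\label{e:tail}
\sum_u\pi(u)\tau_u(M)=O(nt\log^2t/M)\qquad\text{for integers } t\le M\le t^2 .
\end{equation}
With $M=t^2$, the left side is the sum of $\pi(g_a)$ over the trivial pieces of light vertices. There are at most $\Pi/t$ other vertices, and the energy of a trivial piece is at most its value. This proves Item~\ref{o:triv}.

Next we show that
\begin{equation}\label{e:key}
\sum_{a\text{ proper}}\beta_a\pi(A_a)s_a=O(nt\log^3t).
\end{equation}
By Claim~\ref{c:tail}, the pieces with $\pi(A_a)\le2t$ contribute $O(nt\log t)$. For $M=2^jt\le t^2$, the pieces with $2M<\pi(A_a)\le4M$ contribute at most $16M^2\sum_u\pi(u)\tau_u(M)/(2M)$. By~\eqref{e:tail} this is $O(nt\log^2t)$, and summing over $j$ gives~\eqref{e:key}.

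Item~\ref{o:size} follows from~\eqref{e:key} and Claim~\ref{c:energy}. For Item~\ref{o:cost}, the walks contribute $O(nt)$. The proper pieces contribute $O(\sum_as_a\pi(g_a))$, which is bounded by~\eqref{e:key}. The trivial pieces of light vertices contribute $O(t^2)\cdot O(n\log^2t/t)$.
\end{proof}

\subsection{Approximating the distance from Hamiltonicity}
We now use the oracle to prove the following theorem.

\begin{theorem}\label{thm:est}
There is an algorithm that, given $\eps$ and query access to a minor-free graph $G$ of unbounded degree, outputs a number that is within $\eps n$ of $\dham(G)$ with probability at least $2/3$. It makes $\tO(\eps^{-2})$ queries and runs in time $2^{\tO(1/\eps)}$.
\end{theorem}

For a piece $a$, let $E_a$ be the set of edges at whose two endpoints $g_a$ is positive, with ratio at most $2$. Let $C_a$ be a largest linear forest in $E_a$, chosen by a fixed deterministic algorithm. Define
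\[
\val(\calP)=\frac12\sum_{a\in\calP}\sum_{e\in C_a}\bar g_a(e).
\]
Let $\calP,\calQ$ be soft partitions. For $a\in\calP$ and $b\in\calQ$ put $k=k_{ab}=g_ag_b$ and
\[
\Delta_{ab}=\frac12\sum_{e\in C_a}\bar k(e)-\frac12\sum_{e\in C_b}\bar k(e),\qquad
T_{ab}=\sum_{e\in C_a}\frac{\bar k(e)}{c_e},\qquad T_{ba}=\sum_{e\in C_b}\frac{\bar k(e)}{c_e}.
\]
Then $\sum_{a,b}\Delta_{ab}=\val(\calP)-\val(\calQ)$ and $\sum_{a,b}\pi(k_{ab})=\Pi$. We use the convention $0/0=0$.

\begin{claim}\label{c:exch}
There are non-negative numbers $X_{ab},Y_{ab},Y_{ba}$ with $|\Delta_{ab}|\le X_{ab}+Y_{ab}+Y_{ba}$ and
\[
\sum_{a,b}\frac{X_{ab}^2}{\pi(k_{ab})}\le40\big(\En(\calP)+\En(\calQ)\big),\qquad
\sum_a\frac{Y_{ab}^2}{T_{ab}}\le9\,\En(g_b)\ \text{ for each }b,\qquad\sum_{a,b}T_{ab}\le6\Pi .
\]
The last two bounds also hold with the roles of $\calP$ and $\calQ$ exchanged.
\end{claim}

\begin{proof}
Let $F=(C_a\cup C_b)\cap E_a\cap E_b$ and define
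\[
X_{ab}=\sum_{e\in F}\nabla k(e),\qquad Y_{ab}=\frac12\sum_{e\in C_a\setminus E_b}\bar k(e),\qquad Y_{ba}=\frac12\sum_{e\in C_b\setminus E_a}\bar k(e).
\]
For $\theta>0$ let $S=\{v:k(v)>\theta\}$. Delete from $C_b$ the edges that meet $S$, and add the edges of $C_a\cap E_b$ that lie inside $S$. The result is a linear forest in $E_b$, so we have added no more edges than we deleted. Integrating over $\theta$ gives
\[
\sum_{e\in C_a\cap E_b}\min_{v\in e}k(v)\le\sum_{e\in C_b}\max_{v\in e}k(v).
\]
The minimum is $(\bar k-\nabla k)/2$, the maximum is $(\bar k+\nabla k)/2$, and $\nabla k\le\bar k$. Hence $\Delta_{ab}\le X_{ab}+Y_{ab}+Y_{ba}$. The bound on $-\Delta_{ab}$ is symmetric.

For $v\in e\in F$ we have $\bar k(e)\le5k(v)$, and $F$ has maximum degree at most $4$. So $\sum_{e\in F}\bar k(e)/c_e\le20\pi(k)$, and Cauchy--Schwarz gives $X_{ab}^2\le40\pi(k)\En(k)$. For $e=\{u,v\}$ let $x=\sum_a\sqrt{g_a(u)g_a(v)}$ and $y=\sum_b\sqrt{g_b(u)g_b(v)}$. Both are at most $1$, so
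\[
\sum_{a,b}\sigma_{k_{ab}}(e)=2-2xy\le(2-2x)+(2-2y)=\sum_a\sigma_{g_a}(e)+\sum_b\sigma_{g_b}(e).
\]
This proves the first bound.

For $e\notin E_b$ we have $\bar g_b(e)\le18\sigma_{g_b}(e)$, because $3/(\sqrt2-1)^2<18$. Thus $\bar k(e)\le18\bar g_a(e)\sigma_{g_b}(e)$. By Cauchy--Schwarz, $Y_{ab}^2\le\frac{18}4T_{ab}\sum_ec_e\bar g_a(e)\sigma_{g_b}(e)$. The second bound follows since $\sum_a\bar g_a(e)=2$.

Finally, $\bar g_a(e)\le3g_a(v)$ for $v\in e\in C_a$. So $\sum_bT_{ab}=\sum_{e\in C_a}\bar g_a(e)/c_e\le6\pi(g_a)$.
\end{proof}

\begin{claim}\label{c:bias}
If $G$ is minor-free then $|\val(\calP_t)-(n-\pc(G))|=O(n\log t/\sqrt t)$.
\end{claim}

\begin{proof}
Let $\calQ$ consist of the single function $\one$. Its energy is $0$ and $\val(\calQ)=n-\pc(G)$. By Claim~\ref{c:exch} and Cauchy--Schwarz, $\sum_{a,b}|\Delta_{ab}|=O(\sqrt{\Pi\,\En(\calP_t)})$. Now apply Item~\ref{o:triv} of Theorem~\ref{thm:oracle}.
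\end{proof}

Let $\calP_1$ consist of the trivial pieces $\one_{\{v\}}$, so that $\val(\calP_1)=0$. The next algorithm compares $\calP=\calP_{2t}$ with $\calQ=\calP_t$. For a piece $a$ of either, let $q_a=t/s_a$ if $a$ is proper and $q_a=0$ otherwise. Put
\[
w_{ab}=\pi(k_{ab})+\frac{q_bT_{ab}+q_aT_{ba}}6 .
\]

\begin{alg}[Comparing two consecutive scales]\label{a:diff}
\textbf{Input:} $t\ge1$. \textbf{Output:} an estimate of $\val(\calP_{2t})-\val(\calP_t)$.
\begin{enumerate}
\item Draw a volume sample $x$. If $x=\bot$, output $0$.
\item Perform one of the following, chosen uniformly.
\begin{enumerate}
\item Obtain $a\in\calP$ and $b\in\calQ$ by calling both oracles on $x$.
\item Obtain $a\in\calP$ by a call on $x$. Select a pair $(e,z)$ with $x\in e\in C_a$ and $z\in e$, each with probability $g_a(z)/(6g_a(x))$. Draw $\zeta$ uniformly from $(0,1]$, and obtain $b\in\calQ$ by a call on $z$ with cap $t/\zeta$. If no pair is selected or no piece is reported, output $0$.
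\item Do as in (b), with the roles of $\calP$ and $\calQ$ exchanged.
\end{enumerate}
\item Output $3Z\Delta_{ab}/w_{ab}$.
\end{enumerate}
\end{alg}

The probabilities in Step 2(b) sum to at most $1$, since $x$ lies on at most two edges of $C_a\subseteq E_a$. The output does not change when $g_a$ or $g_b$ is rescaled, so the answers of the oracles determine it.

\begin{claim}\label{c:var}
On a minor-free graph, the output of Algorithm~\ref{a:diff} has mean $\val(\calP_{2t})-\val(\calP_t)$ and second moment $O(Zn\log^4(2t)/t)$. Apart from the volume sample, it makes $O(t\log^3(2t))$ queries in expectation.
\end{claim}

\begin{proof}
Option (a) produces the pair $(a,b)$ with probability $\pi(k_{ab})/Z$. Option (b) produces it with probability
\[
\sum_{e\in C_a}\sum_{x\in e}\sum_{z\in e}\frac{\pi(x)}Z\,g_a(x)\,\frac{g_a(z)}{6g_a(x)}\,g_b(z)\,q_b=\frac{q_bT_{ab}}{6Z},
\]
and option (c) is symmetric. So the pair has total probability $w_{ab}/(3Z)$. This is positive whenever $\Delta_{ab}\ne0$. Hence the mean is $\sum\Delta_{ab}$ and the second moment is $3Z\sum\Delta_{ab}^2/w_{ab}$.

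If $a$ or $b$ is the trivial piece of $v$, then $|\Delta_{ab}|\le k_{ab}(v)\le w_{ab}$. By Item~\ref{o:triv}, such pairs contribute $O(n\log^2(2t)/t)$ to the last sum. If both pieces are proper, then
\[
\frac{\Delta_{ab}^2}{w_{ab}}\le\frac{3X_{ab}^2}{\pi(k_{ab})}+\frac{18s_b}t\cdot\frac{Y_{ab}^2}{T_{ab}}+\frac{18s_a}t\cdot\frac{Y_{ba}^2}{T_{ba}} .
\]
By Claim~\ref{c:exch} and Items~\ref{o:triv} and~\ref{o:size}, these terms sum to $O(n\log^4(2t)/t)$.

The calls on $x$ cost $O(t\log^3(2t))$ in expectation by Item~\ref{o:cost}. The capped call costs $O(t+\int_0^1\min\{t/\zeta,t^2\}\,d\zeta)=O(t\log(2t))$ by Item~\ref{o:cap}, whatever $z$ is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
Choose a power of two $t^*=O(\eps^{-2}\log^2(1/\eps))$ for which the error in Claim~\ref{c:bias} is at most $\eps n/2$. For each $t=1,2,4,\dots,t^*/2$, average $\lceil C\log^6(1/\eps)/(\eps^2t)\rceil$ independent runs of Algorithm~\ref{a:diff}. Output $n-1$ minus the sum of these averages.

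By Claim~\ref{c:var} the sum has mean $\val(\calP_{t^*})$. For a large constant $C$ its variance is at most $\eps^2n^2/40$. So it is within $\eps n/2$ of its mean with probability at least $9/10$, and then the output is within $\eps n$ of $\pc(G)-1$. The expected number of queries is $\tO(\eps^{-2})$. We halt if ten times this bound is exceeded, which happens with probability at most $1/10$. Every forest $C_a$ is then computed in a graph on $\tO(\eps^{-2})$ vertices, in time $2^{\tO(1/\eps)}$. The remaining computation is polynomial in $1/\eps$.
\end{proof}

\subsection{Testing Hamiltonicity with one-sided error}
Our goal in this section is the following theorem.

\begin{theorem}\label{thm:one}
Algorithm~\ref{a:one} accepts every Hamiltonian graph with probability $1$. It rejects with probability at least $2/3$ every minor-free graph, of any maximum degree, that is $\eps$-far from being Hamiltonian. On minor-free graphs it makes $\tO(\eps^{-2})$ queries and runs in time $2^{\tO(1/\eps)}$.
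\end{theorem}

A non-empty set $S$ is a \emph{witness} if $\pc(G[S])>|N(S)|+1$, or if $N(S)=\emptyset$ and $S\ne V$. This is a vertex version of the edge-cut condition in~\cite{LS21}.

\begin{claim}\label{c:wit}
Suppose that $G$ is not Hamiltonian, and let $X$ be the set of endpoints of the paths in a minimum path cover. If $S$ is not a witness then $|X\cap S|\le6|N(S)|$.
\end{claim}

\begin{proof}
In the cover, the degrees of the vertices of $S$ sum to at most $2|S|-|X\cap S|$, and at most $2|N(S)|$ edges leave $S$. So at most $|S|-|X\cap S|/2+|N(S)|$ of its edges meet $S$. We could replace them by a largest linear forest of $G[S]$, so their number is at least $|S|-\pc(G[S])$. Hence $|X\cap S|\le2\pc(G[S])+2|N(S)|\le4|N(S)|+2$. Since $V$ is a witness, either $S$ is empty or $|N(S)|\ge1$.
\end{proof}

Besides the oracle, the tester uses the following search procedure.

\begin{claim}\label{c:flow}
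Given $T\subseteq V$ and an integer $m\ge1$, a procedure $\mathrm{Explore}(T,m)$ makes $O(m|T|)$ queries and reads all vertices of a set $A$ with the following property. For all $U\subseteq V$ and $T'\subseteq T\cap U$, the set $S=A\cap U$ satisfies
\[
|T'\cap S|-|N(S)|\ge|T'|-|N(U)|-\pi(U)/m .
\]
\end{claim}

\begin{proof}
Each vertex $v$ has $m$ slots and a bin of capacity $\pi(v)$. It owns $2m$ tokens if $v\in T$, and $m$ tokens otherwise. A token of $v$ may be placed in the bin of $v$ or in a slot of a vertex of $N[\{v\}]$. Initially each vertex fills its own slots, and $m|T|$ tokens are unplaced. Write $v\to v'$ if some slot in $N[\{v\}]$ holds a token of $v'$.

Search along these arcs from the owners of unplaced tokens, reading only vertices whose bins are full. Suppose the search finds a simple path $v_0\to\dots\to v_j$ to a vertex whose bin is not full. Then an unplaced token of $v_0$ takes the slot of a token of $v_1$, which takes the slot of a token of $v_2$, and so on. The token of $v_j$ goes to its bin. Repeat this while possible. All slots stay occupied, and the bins only gain tokens, at most $m|T|$ in total. So the vertices read have volume at most $m|T|$.

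Let $A$ be the set reached by the last search. It has been read, it contains all owners of unplaced tokens, and all slots in $N[A]$ hold tokens of $A$. So every token of $U\setminus S$ lies in a bin of $U$ or in a slot of $N[U]\setminus N[S]$. Thus
\[
m|U\setminus S|+m|T'\setminus S|\le\pi(U)+m\big(|U\setminus S|+|N(U)|-|N(S)|\big),
\]
which is the required inequality.
\end{proof}

Let $C$ be a large constant and let $C'$ be large in terms of $C$. Put
\[
\gamma=\frac\eps{C\log^2(1/\eps)},\qquad\Lambda=C'\log^2(1/\eps),\qquad s=\Big\lceil\frac{2(2\kappa+1)}\gamma\Big\rceil,\qquad k=4\kappa+6,\qquad K=\kappa+2k .
\]

\begin{alg}[Testing Hamiltonicity with one-sided error]\label{a:one}
\textbf{Input:} $\eps$ and query access to $G$. \textbf{Output:} ACCEPT or REJECT.
\begin{enumerate}
\item For each of $\lceil\Lambda/\gamma\rceil$ uniform vertices $v$, run $\mathrm{Explore}(\{v\},2s)$.
\item For each power of two $\beta\in[1/(8s),1]$, draw $\lceil\Lambda\beta/\gamma\rceil$ volume samples. For each sampled vertex that has neighbors, let $T$ consist of $\lceil\Lambda/\beta\rceil$ independent uniform neighbors, and run $\mathrm{Explore}(T,2s)$.
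\item For each power of two $\eta\in[\gamma,1]$, draw $\lceil\Lambda/\eta\rceil$ volume samples. Call the oracle on each sampled vertex with scale $t_\eta=\lceil\Lambda\eta/\gamma^2\rceil$.
\item Let $A$ be the set of all vertices read. REJECT if $A$ contains a connected component of $G$ other than $V$. Also REJECT if no linear forest $F$, made of edges that meet $A$, satisfies $\sum_{v\in A}\deg_F(v)\ge2|A|-2$. Otherwise ACCEPT.
\end{enumerate}
\end{alg}

By Claim~\ref{c:flow} and Item~\ref{o:cost} of Theorem~\ref{thm:oracle}, the expected number of queries on a minor-free graph is $\tO(\gamma^{-2})$. The algorithm halts and accepts if ten times this bound is exceeded. We ignore this rule in the next claims, and we assume in them that $G$ is minor-free.

Call $G$ \emph{fragile} if, for some $Y\subseteq V$, the graph $G-Y$ has more than $K|Y|+\gamma n$ components.

\begin{claim}\label{c:fragile}
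If $G$ is fragile and not Hamiltonian, then Steps 1 and 2 read a witness with probability at least $9/10$.
\end{claim}

\begin{proof}
We build a graph $J$ on $Y$, initially with no edges. Go over the components $Q$ of $G-Y$. If two vertices of $N(Q)$ are not yet adjacent in $J$, join one such pair and discard $Q$. Then $J$ is a minor of $G$, so at most $\kappa|Y|$ components are discarded. The neighborhood of every other component is a clique of $J$. Discard also the components of volume greater than $s$, of which there are at most $\gamma n/2$. More than $2k|Y|+\gamma n/2$ components remain.

Suppose that at least $\gamma n/4$ of them have no neighbors. With probability at least $9/10$, Step 1 picks a vertex $v$ in such a component $U$. Claim~\ref{c:flow} with $T'=\{v\}$ gives a set $S$ that has been read, with $v\in S$ and $N(S)=\emptyset$. This set is a witness.

Otherwise, order $Y$ so that every vertex has at most $2\kappa$ later neighbors in $J$. Assign each remaining component that has neighbors to its first neighbor. The components assigned to a vertex $h$ then have at most $2\kappa+1$ neighbors altogether. Let $m(h)\le\deg(h)$ be the number of these components.

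The vertices with $m(h)<2k$ account for at most $2k|Y|$ components. Those with $m(h)/\pi(h)<1/(4s)$ account for at most $\gamma n/8$. So at least $\gamma n/8$ components are assigned to other vertices. Hence, for some $\beta$ of Step 2, the vertices with $m(h)\ge2k$ and $\beta\le m(h)/\pi(h)<2\beta$ have total volume $\Omega(\gamma n/(\beta\log(1/\gamma)))$. Step 2 samples such a vertex $h$ with probability at least $19/20$.

As long as fewer than $k$ components of $h$ have been hit, a uniform neighbor of $h$ hits a new one with probability at least $\beta/2$. So $T$ hits $k$ of them with probability at least $19/20$. Let $U$ be their union, and let $T'\subseteq T$ contain one vertex from each. Claim~\ref{c:flow} gives a set $S\subseteq U$ that has been read, with
\[
|T'\cap S|-|N(S)|\ge k-(2\kappa+1)-k/2=2 .
\]
The vertices of $T'\cap S$ lie in different components of $G[S]$. Thus $S$ is a witness.
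\end{proof}

If $G$ is not fragile, then adjacencies to a small set $H$ can be paid for by a small measure.

\begin{claim}\label{c:mark}
Suppose that $G$ is not fragile, and let $C_0=\kappa K+1$. For every $H\subseteq V$ there is a non-negative measure $\mu$ on $V\setminus H$, of total mass $O(|H|+\gamma n)$, such that
\[
|N(S)\cap H|\le C_0|N(S)\setminus H|+\mu(S)\qquad\text{for all }S\subseteq V\setminus H .
\]
\end{claim}

\begin{proof}
Start with $W_1=V\setminus H$. As long as some $S\subseteq W_i$ has $|N(S)\cap H|>C_0|N(S)\cap W_i|$, let $S_i$ be such a set that is minimal under inclusion. Put $B_i=N(S_i)\cap W_i$ and $W_{i+1}=W_i\setminus(S_i\cup B_i)$. Let $W_\infty$ be the final set, let $B=\bigcup_iB_i$, and let $x=\sum_i|N(S_i)\cap H|$.

Each $S_i$ is a union of components of $G-(H\cup B)$. There are at most $K(|H|+|B|)+\gamma n$ such components. Contracting them and applying Fact~\ref{f:sparse} gives
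\[
C_0|B|\le x\le\kappa\big(K(|H|+|B|)+\gamma n+|H|\big).
\]
By the choice of $C_0$, both $|B|$ and $x$ are $O(|H|+\gamma n)$. Let $\mu$ put mass $|N(S_i)\cap H|$ on one vertex of each $S_i$, and mass $C_0+|N(\{v\})\cap H|$ on each $v\in B$. The total mass is at most $x+C_0|B|+\kappa(|B|+|H|)$.

Given $S$, we bound the number of neighbors in $H$ of each of its parts. For $S\cap B$ this number is at most $\mu(S\cap B)-C_0|S\cap B|$. For $S\cap W_\infty$ it is at most $C_0|N(S)\cap W_\infty|$, because the process has stopped. If $S\supseteq S_i$, then for $S\cap S_i$ it is $\mu(S_i)$. Otherwise, by the minimality of $S_i$, it is at most
\[
C_0|N(S\cap S_i)\cap W_i|\le C_0|N(S)\cap(S_i\cup B_i)|+C_0|S\cap B_i| .
\]
The sets $S_i\cup B_i$ and $W_\infty$ partition $V\setminus H$, so adding these bounds proves the claim.
\end{proof}

\begin{claim}\label{c:halve}
If $G$ is not fragile and is $\eps$-far from being Hamiltonian, then Step 3 reads a witness with probability at least $9/10$.
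\end{claim}

\begin{proof}
Call a piece \emph{good} if it is proper and its support contains a witness. Let $f_\eta$ be the sum of $g_a$ over the good pieces of $\calP_{t_\eta}$. One sample in Step 3 gives a good piece with probability $\pi(f_\eta)/Z$. So we are done if $\pi(f_\eta)\ge\eta\Pi/8$ for some $\eta$. Assume that there is no such $\eta$.

Let $X$ be as in Claim~\ref{c:wit}, so that $|X|>\eps n$. Let $i^*=O(\log(1/\eps))$ be the least integer with $2^{-i^*}\Pi\le\eps n/2$. We construct sets $V=U_0\supseteq\dots\supseteq U_{i^*}$ with
\begin{equation}\label{e:ind}
\pi(U_i)\le2^{-i}\Pi,\qquad|N(U_{i+1})|\le|N(U_i)|+O(\gamma n),\qquad|X\cap U_i\setminus U_{i+1}|=O(|N(U_i)|+\gamma n),
\end{equation}
where the constants depend only on $r$. It follows that $|X|\le\eps n/2+O((i^*)^2\gamma n)$. For large $C$ this is at most $\eps n$, a contradiction.

Suppose that $U_i$ is given, with $i<i^*$. Let $\eta=2^{-i}\ge\gamma$ and $\calP=\calP_{t_\eta}$. By Item~\ref{o:triv} of Theorem~\ref{thm:oracle} and the choice of $C'$, both $\En(\calP)$ and the total value of the trivial pieces are at most $\gamma^2n/\eta\le\gamma n$. Put
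\[
D=\eta/\gamma,\qquad H=N(U_i)\cup\{v\in U_i:\pi(v)>D\},\qquad U=U_i\setminus H .
\]
Then $|H|\le|N(U_i)|+\gamma\Pi$ and $N(U)\subseteq H$.

\emph{Boundaries of level sets.} Order $U$ by increasing volume, breaking ties arbitrarily. For $w\in U$, let $N^-[w]$ consist of $w$ and its earlier neighbors in $U$. For $S\subseteq U$, let $\partial S$ be the set of $w\in U$ for which $N^-[w]$ meets both $S$ and $U\setminus S$, and let $S^\circ=S\setminus\partial S$. The later endpoint of any edge between $S$ and $U\setminus S$ is in $\partial S$. Hence
\begin{equation}\label{e:bd}
N(S^\circ)\subseteq H\cup\partial S .
\end{equation}
For $g:V\to[0,1]$ let $S_\theta(g)=\{v\in U:g(v)>\theta\}$ and
\[
\osc(g)=\int_0^1|\partial S_\theta(g)|\,d\theta=\sum_{w\in U}\Big(\max_{N^-[w]}g-\min_{N^-[w]}g\Big).
\]
The second expression shows that $\osc$ is subadditive. Let $y_w=\max_{u\in N^-[w]}|\sqrt{g(u)}-\sqrt{g(w)}|$. The term of $w$ is at most $2y_w^2+4y_w\sqrt{g(w)}$. Also $\sum_wy_w^2/\pi(w)\le2\En(g)$, since an edge from $w$ to an earlier vertex has $c_e\ge1/(2\pi(w))$. By Cauchy--Schwarz, $\osc(g)\le4D\En(g)+4\sqrt{2\En(g)\pi(g\one_U)}$. A second application of Cauchy--Schwarz gives
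\begin{equation}\label{e:osc}
\sum_{a\in\calP}\osc(g_a)\le4D\En(\calP)+4\sqrt{2\En(\calP)\,\eta\Pi}=O(\gamma n).
\end{equation}

\emph{Pieces that are not good cover little of $X$.} Let $\mu$ be the measure of Claim~\ref{c:mark} for $H$. Let $a$ be proper and not good, and let $S=S_\theta(g_a)$. Then $S^\circ$ is not a witness. By Claims~\ref{c:wit} and~\ref{c:mark} and by~\eqref{e:bd},
\[
|X\cap S|\le|\partial S|+6|N(S^\circ)|\le(6C_0+7)|\partial S|+6\mu(S).
\]
Integrate over $\theta$, sum over these pieces, and add the trivial pieces. With~\eqref{e:osc} this gives
\begin{equation}\label{e:loss}
\sum_{v\in X\cap U}(1-f_\eta(v))=O(|H|+\gamma n).
\end{equation}

\emph{The next set.} Let $S=S_\theta(f_\eta)$ for a uniform $\theta\in(0,1)$. The expectation of $\pi(S)$ is at most $\eta\Pi/8$. That of $|\partial S|$ is $O(\gamma n)$, by~\eqref{e:osc} and subadditivity. That of $|X\cap U\setminus S|$ is the left side of~\eqref{e:loss}. By Markov's inequality, for some $\theta$ all three are at most four times these bounds. By~\eqref{e:bd}, the set $U_{i+1}=S^\circ$ then satisfies~\eqref{e:ind}.
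\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
If $G$ has a Hamiltonian path, then $G$ is connected, and the edges of the path that meet $A$ form a forest as in Step 4. So the algorithm accepts.

Let $G$ be minor-free and $\eps$-far. By Claims~\ref{c:fragile} and~\ref{c:halve}, with probability at least $2/3$ the query budget is respected and $A$ contains a witness $S$. If $N(S)=\emptyset$ and $S\ne V$, the first test of Step 4 rejects. Otherwise $\pc(G[S])>|N(S)|+1$. A forest $F$ as in Step 4 would give
\[
2|S|-2\le\sum_{v\in S}\deg_F(v)\le2\big(|S|-\pc(G[S])\big)+2|N(S)|,
\]
which is impossible. So the second test rejects. This test is a maximum weight linear forest problem, with weights $|e\cap A|$, on $\tO(\eps^{-2})$ vertices. It takes time $2^{\tO(1/\eps)}$.
\end{proof}

\section{Minor-free graphs with bounded degrees}

\subsection{Lower bounds for testing Hamiltonicity}
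We use \emph{randomized Gap-ETH}~\cite{Din16,MR17} in its bounded-occurrence form. It concerns 3-CNF formulas with $k$ clauses in which each variable occurs $O(1)$ times. It asserts that, for some constant $\delta>0$, no randomized algorithm running in time $2^{o(k)}$ distinguishes satisfiable formulas from those in which every assignment violates at least $\delta k$ clauses.

\begin{theorem}\label{thm:lb}
For every sufficiently small $\eps$ and every $n\ge\eps^{-2}$, testing Hamiltonicity with two-sided error in planar graphs with $n$ vertices and maximum degree $4$ requires $\Omega(\eps^{-2})$ queries. Under randomized Gap-ETH, no such tester runs in time $2^{o(1/\eps)}\poly(n)$.
\end{theorem}

In this section a \emph{formula} has Boolean variables, clauses and pins. A clause $(x,y,z)$ requires exactly one of three distinct variables to be $1$. A pin prescribes the value of one variable. Each variable has at most one pin, and lies in at least one and at most $O(1)$ clauses. A formula is \emph{planar} if its variable--clause incidence graph is planar. Let $\viol(\Phi)$ be the least number of clauses and pins violated by an assignment.

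\begin{claim}\label{c:red}
There is a constant $C_1$ such that, from a planar formula $\Phi$ with $N$ clauses and any $n\ge C_1N$, one can build in polynomial time a planar graph $G_\Phi$ with $n$ vertices and maximum degree $4$ that has the following properties.
\begin{enumerate}
\item If $\Phi$ is satisfiable then $G_\Phi$ has a Hamiltonian cycle.
\item $\pc(G_\Phi)=\Omega(\viol(\Phi))$.
\item Once the clauses and the set of pinned variables are fixed, each adjacency list depends on the value of at most one pin.
\end{enumerate}
\end{claim}

\begin{proof}
We use two gadgets. A \emph{switch} consists of two terminals joined by two parallel edges, called \emph{tracks}. A \emph{fan} consists of a path $v_0v_1v_2v_3$, whose three edges are tracks, and a hub adjacent to all four vertices. Its terminals are $v_0$ and $v_3$.

Draw the incidence graph in the plane and call its edges \emph{lines}. Add auxiliary edges to make it connected, and take the boundary of a thin neighborhood of a spanning tree. This is a simple closed curve that passes next to every node and crosses each line at most twice. Place on the curve a switch next to each variable and a fan next to each clause, so that the curve enters and leaves through the terminals.

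The lines of a node now reach its gadget from one side. For a variable, attach all of them to the track on that side, which we call its \emph{first} track. For a clause, draw the hub on the other side and attach one line to each track. Wherever a line crosses the curve, insert another switch and cut the line into two lines, each attached to the track that faces it. Replace the arcs of the curve between gadgets by \emph{connector} paths with at least one inner vertex.

Next replace every line by a \emph{ladder}, which is the exclusive-or gadget of~\cite{GJT76}. To do so, subdivide its two tracks by four consecutive new vertices each, $a_1,\dots,a_4$ and $b_1,\dots,b_4$, and join $a_i$ to $b_i$ by a \emph{rung} of length two. Number the vertices so that the rungs do not cross. For a pin $x=1$, delete the second track of the switch of $x$, which is a single edge. For a pin $x=0$, delete the first edge of its first track. The graph is simple and planar, has maximum degree $4$, and has $O(N)$ vertices. Lengthen one connector to reach $n$ vertices. Property 3 is immediate.

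Before the deletions, each track is a path with $4j+1$ edges for some $j\ge0$. In a subgraph, we call the track \emph{on} if exactly its odd-numbered edges are used, and \emph{off} if exactly its even-numbered edges are used.

Suppose that $\Phi$ is satisfied by some assignment. In the switch of $x$, select the first track if $x=1$ and the second otherwise. Propagate this choice so that each ladder and each inserted switch has exactly one selected track. A fan track is then unselected exactly when its variable is $1$, which happens once in each fan. Go around the curve along the selected tracks, using each hub in place of the unselected track of its fan. In each ladder, with $a_1,\dots,a_4$ on the selected track, replace $a_1a_2a_3a_4$ by the route $a_1,b_1,b_2,a_2,a_3,b_3,b_4,a_4$ through the rungs. The result is a Hamiltonian cycle that avoids the deleted edges.

For Property 2, let $F$ be a cover by $p$ paths. At most $2p$ vertices have degree less than $2$ in $F$. Call them \emph{defects}. Set $x=1$ if and only if $F$ uses the first edge of the first track of $x$. The gadgets of a clause are its fan, the switches of its variables, and the switches inserted on its lines. The gadget of a pin is the switch of its variable. The \emph{zone} of a clause or pin consists of its gadgets, all ladders attached to them, and the connector vertices adjacent to them. Every vertex is in $O(1)$ zones. So it suffices to show that a clause or pin is satisfied if its zone has no defect.

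In such a zone, $F$ uses all rungs and the connector edges at the terminals, as they are incident to vertices of degree two. So every inner vertex of a track has exactly one track edge in $F$, and every track of these gadgets is on or off. In a switch, exactly one track is on. In a fan, the degrees of $v_0,\dots,v_3$ sum to $8$, of which $2$ come from connectors and $2$ from the hub. So exactly two of its tracks are on. The two tracks of a ladder cannot both be on, since $a_2a_3$ and $b_2b_3$ would close a cycle with two rungs. They cannot both be off, because of $a_1a_2$ and $b_1b_2$. Hence a fan track is off exactly when its variable is $1$, and the clause is satisfied. A pin is satisfied because its deleted edge is not used.
\end{proof}

We need two standard constructions. First, the equation $x\oplus y\oplus z=1$ is expressed by the clauses $(x,\alpha_1,\alpha_2)$, $(y,\alpha_2,\alpha_3)$, $(z,\alpha_3,\alpha_1)$ with new variables $\alpha_i$. This preserves planarity.

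Second, crossings can be removed. Draw an incidence graph with $O(k)$ edges by straight segments in general position, so that there are $O(k^2)$ crossings. Cut each edge at its crossings. The first part carries the original variable, each later part carries a new variable, and the constraint uses the last one. At a crossing where $x$ continues as $x'$ and $y$ continues as $y'$, put a new variable $w$ and add
\[
x\oplus y\oplus w=1,\qquad x'\oplus y\oplus w=1,\qquad x\oplus y'\oplus w=1 .
\]
Draw each equation in the angle between its two parts. The drawing is planar, and the equations can be satisfied exactly when $x'=x$ and $y'=y$. A violation at one crossing affects at most two of the original constraints.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
There is a constant $\delta>0$ such that for all large $k$ there is a $2k\times k$ matrix $B$ over $\mathbb F_2$, with three ones in each row and six in each column, in which every set of at most $\delta k$ rows is linearly independent~\cite{Gal63,BOT02}. Take $k$ odd. For $y\in\mathbb F_2^{2k\times k}$ let $b(y)\in\mathbb F_2^{2k}$ be its vector of row sums.

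We express the system $Bx=b(y)$ as a planar formula $\Phi_y$. Draw the incidence graph of $B$ and remove the crossings as above. Introduce a variable for each entry of $y$, pinned to that entry. Row $i$ says that a sum of $k+3$ variables is $0$. Using $k$ new variables, split it into a chain of $k+1$ equations with three terms and right-hand side $1$. This is valid because $k+1$ is even, and it creates no crossings. Finally, express all equations by clauses. The formula has $O(k^2)$ clauses, and only its pins depend on $y$. It is satisfiable if $b(y)$ is in the image of $B$. In general, $2\viol(\Phi_y)$ is at least the Hamming distance from $b(y)$ to this image.

Let $k=\Theta(1/\eps)$ with a small enough constant. Let $G_y$ be the $n$-vertex graph that Claim~\ref{c:red} gives for $\Theta(n/k^2)$ disjoint copies of $\Phi_y$. The answer to any query depends on at most one entry of $y$. We compare two distributions.

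If $y$ is uniform, then so is $b(y)$. A Hamming ball of radius $k/5$ in $\mathbb F_2^{2k}$ has at most $2^{0.94k}$ points, and the image of $B$ has at most $2^k$ points. So $\viol(\Phi_y)\ge k/10$ with probability at least $1-2^{-0.06k}$. In this case $\pc(G_y)=\Omega(n/k)$, and $G_y$ is $\eps$-far by the choice of $k$.

If $y$ is uniform in the subspace $\{y:b(y)\in\mathrm{Im}\,B\}$, then $G_y$ is Hamiltonian. A non-zero vector orthogonal to this subspace is obtained from a non-zero $z$ with $z^{\top}B=0$ by repeating each entry $k$ times. Its weight is therefore greater than $\delta k^2$. So every set of at most $\delta k^2$ entries of $y$ is uniformly distributed.

Hence every transcript of at most $\delta k^2$ queries has the same probability under both distributions. A tester must therefore make $\Omega(\eps^{-2})$ queries.

For the running time, take a 3-CNF formula as in Gap-ETH. For each variable $x$ add a variable $\bar x$ and a clause $(x,\bar x,o)$, where $o$ is new and pinned to $0$. Replace each disjunction $\ell_1\vee\ell_2\vee\ell_3$ by the usual clauses $(\bar\ell_1,\alpha_1,\alpha_2)$, $(\alpha_2,\ell_2,\alpha_3)$, $(\alpha_3,\alpha_4,\bar\ell_3)$ with new variables $\alpha_i$. These can be satisfied exactly when the disjunction holds. Remove the crossings and apply Claim~\ref{c:red}. We get a graph on $\Theta(k^2)$ vertices that is Hamiltonian in the satisfiable case and has $\pc=\Omega(k)$ in the other case. A tester with $\eps=\Theta(1/k)$ distinguishes these cases.
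\end{proof}

\subsection{Testing monotone and additive properties}
A property is \emph{monotone} if it is closed under taking subgraphs, and \emph{additive} if it is closed under disjoint unions. In this section the maximum degree is bounded by a constant $d$.

\begin{theorem}\label{thm:mon}
Every monotone and additive property $\calT$ can be tested in minor-free graphs of maximum degree $d$ with one-sided error and $\tO(\eps^{-2})$ queries. If all graphs in $\calT$ are minor-free, then $\calT$ can be tested in \emph{all} graphs of maximum degree $d$ with two-sided error and $\tO(\eps^{-2})$ queries.
\end{theorem}

\begin{proof}
We may assume that $\calT$ contains the one-vertex graph. Take $\gamma$ and $t_\eta$ as in Algorithm~\ref{a:one}, with constants that may depend on $d$. For each power of two $\eta\in[\gamma,1]$, call the oracle with scale $t_\eta$ on $\lceil20/\eta\rceil$ uniform vertices. Reject if a proper piece $a$ with $G[A_a]\notin\calT$ is returned. Stop with an \emph{alarm} if a trivial piece is returned or a budget of $\tO(\eps^{-2})$ queries is exceeded. The first tester accepts on an alarm and the second rejects. In all other cases both accept.

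On a minor-free graph, Item~\ref{o:triv} of Theorem~\ref{thm:oracle} and the choice of $C'$ bound the probability of seeing a trivial piece by $\sum_\eta\gamma^2/(40\eta^2)\le1/20$. By Item~\ref{o:cost}, a suitable budget is exceeded with probability at most $1/20$. So an alarm has probability at most $1/10$, and both testers behave correctly on graphs in $\calT$.

Call a piece \emph{bad} if it is trivial or if $G[A_a]\notin\calT$. Let $f_\eta$ be the sum of the bad pieces at scale $t_\eta$. If $\sum_vf_\eta(v)>\eta n/8$ for some $\eta$, then the calls, run to completion, return a bad piece with probability at least $9/10$. This suffices for both testers. Assume that there is no such $\eta$. We show that $G$ is not $\eps$-far from $\calT$, without assuming that $G$ is minor-free.

Let $|U|\le\eta n$. We round the function $f_\eta$ and the pieces that are not bad, as in Kleinberg and Tardos~\cite{KT02}. Repeatedly choose one of these functions $g$ and a threshold $\theta\in(0,1)$ uniformly, and give label $g$ to all unlabeled $v\in U$ with $g(v)>\theta$. Vertex $v$ gets label $g$ with probability $g(v)$. The endpoints of an edge $e$ get different labels with probability at most $\sum_g\nabla g(e)\le2\sum_{a\text{ proper}}\nabla g_a(e)$. By Cauchy--Schwarz and Item~\ref{o:en}, the expected number of such edges in $G[U]$ is
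\[
O\Big(\Big(|U|\sum_{a\text{ proper}}\En(g_a)\Big)^{1/2}\Big)=O(\gamma n).
\]
So some labeling cuts $O(\gamma n)$ edges and gives label $f_\eta$ to at most $\eta n/2$ vertices. Every other label class induces a graph in $\calT$. Delete the cut edges, and continue with $\eta/2$ and the vertices labeled $f_\eta$.

Start this process with $U=V$ and $\eta=1$. When $\eta<\gamma$, delete all edges of $G[U]$. In total we delete $O(\gamma n\log(1/\gamma))\le\eps n$ edges, and the remaining graph is in $\calT$ by additivity.
\end{proof}

\appendix
\section{Omitted proofs and details}
\subsection{Proof of Claim~\ref{c:sample}}
Let $D=4(8\kappa+1)$, $V_0=\{v:\pi(v)\le D\}$, $J=\lceil\log(2/\delta)\rceil$ and $Z=DnJ$. Consider the walk that moves from $v$ to a uniform vertex of $N[\{v\}]$. It is reversible with respect to $\pi$.

Pick a uniform vertex $v$. If $v\in V_0$, continue with probability $\pi(v)/D$. Pick $j$ uniformly from $\{0,\dots,J-1\}$ and walk $j$ steps from $v$. If none of these steps lands in $V_0$, output the final vertex. In every other case output $\bot$. By reversing the walk, the probability of output $x$ is
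\[
\frac{\pi(x)}Z\cdot\Pr[\text{the walk from $x$ is in $V_0$ at some time in }\{0,\dots,J-1\}].
\]
Let $P$ be the transition matrix restricted to $V\setminus V_0$. The distance from an exact volume sample is then $\langle\one,P^{J-1}\one\rangle/Z$, where the inner product is taken over $V\setminus V_0$.

Order the vertices as in Fact~\ref{f:sparse}. For an edge with earlier endpoint $u$ and later endpoint $v$, use $2|f(u)f(v)|\le4f(u)^2+f(v)^2/4$. For $f$ supported outside $V_0$ this gives
\[
|\langle f,Pf\rangle|\le\sum_vf(v)^2+2\sum_{\{u,v\}\in E}|f(u)f(v)|\le\sum_vf(v)^2\Big(1+8\kappa+\frac{\pi(v)}4\Big)\le\frac12\langle f,f\rangle .
\]
Since $P$ is self-adjoint, its norm is at most $1/2$. So the distance is at most $2^{1-J}\Pi/Z\le\delta$. \qed

\end{document}
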